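\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}

\begin{document}
\title[Solutions with prescribed decay rates]{Chern-Simons vortices with prescribed decay rates for every simple gauge group and every vacuum in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the self-dual Chern-Simons system in $\R^2$ associated with a simple Lie algebra of any rank. Each component of a non-topological or mixed type solution either converges at infinity or behaves like $-2\beta_a\ln|x|$. For every vacuum and every configuration of vortex points, we show that all sufficiently large rates $\beta_a$ can be prescribed independently of each other, apart from a locally finite family of algebraic hypersurfaces. The proof finds an energy barrier around a system of concentric domain walls. A Borsuk-Ulam argument turns this barrier into a min-max scheme for the non-symmetric problem, with no nondegeneracy assumption.
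\end{abstract}
\maketitle

\section{Introduction}

This article concerns the relativistic self-dual Chern-Simons model with a non-Abelian gauge group, due to Kao and Lee \cite{KL} and Dunne \cite{D}. Suppose that the Higgs field is a combination of simple root vectors and that the gauge field takes values in the Cartan subalgebra. With the physical constants normalized, the self-dual equations become
\begin{equation}\label{cs}
\Delta u_a+\sum_{b=1}^lK_{ba}e^{u_b}\Big(1-\sum_{c=1}^lK_{cb}e^{u_c}\Big)=4\pi\sum_{j=1}^{N_a}\delta_{p^a_j}\quad\mbox{in }\R^2,\quad a=1,\dots,l.
\end{equation}
Here $K$ is the Cartan matrix of a simple Lie algebra of rank $l$. The vortex points $p^a_j$ may coincide.

The vacua of \eqref{cs} correspond to the subsets $S\subset\{1,\dots,l\}$. Let $J$ be the complement of $S$, and let $(v_b)_{b\in S}$ be the positive solution of $\sum_{c\in S}K_{cb}v_c=1$ $(b\in S)$. Given $\beta\in(1,\infty)^J$, we say that a solution is of \emph{type $(S,\beta)$} if, as $|x|\to\infty$,
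\[
u_b(x)\to\ln v_b\quad(b\in S),\qquad u_a(x)=-2\beta_a\ln|x|+O(1)\quad(a\in J).
\]
It is called
\begin{enumerate}
\item[(i)] topological if $J=\emptyset$,
\item[(ii)] non-topological if $S=\emptyset$,
\item[(iii)] of mixed type otherwise.
\end{enumerate}
Yang \cite{Y} found topological solutions for all vortex points. In the other two cases the magnetic fluxes are not quantized, and prescribing them amounts to prescribing $\beta$. The basic question is which $\beta$ occur for given vortex points; see \cite{KLL}.

For $l=1$, after the work of Chae and Imanuvilov \cite{CI} and of Chan, Fu and Lin \cite{CFL}, degree theory was used by Choe, Kim and Lin \cite{CKL} to attain every $\beta>N_1+2$ with finitely many exceptions. For systems, the available results concern rank two. When the vortex points coincide, Huang and Lin \cite{HL} classified the radial solutions. Radial non-topological solutions with $\beta$ in certain polygonal regions were obtained in \cite{CKL2,CL1}, and radial mixed type solutions are also known (see the introduction of \cite{CKLL}). For distinct vortex points the constructions are perturbative. Ao, Lin and Wei \cite{ALW} treat $\beta$ near the value given by the Toda system, and Kuo, Lee and Lin \cite{KLL} treat $\beta$ near a line. Choe, Kim, Lee and Lin \cite{CKLL} find mixed type solutions with $\beta$ near one value, assuming that a scalar topological solution is non-degenerate. The last two papers are intended as first steps towards prescribing $\beta$.

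Our result covers all ranks, all vacua and all vortex points.

\begin{theorem}\label{main}
Let $K$ be the Cartan matrix of a simple Lie algebra, let $J\neq\emptyset$, and let the vortex points be arbitrary. There exist $\beta_*>1$ and a set $\Sigma\subset\R^J$, each bounded part of which lies in the zero set of a nonzero polynomial, such that \eqref{cs} has a solution of type $(S,\beta)$ whenever
\[
\min_{a\in J}\beta_a\ge\beta_*\quad\mbox{and}\quad\beta\notin\Sigma .
\]
If all vortex points are at the origin, or if there are none, the solution can be chosen radially symmetric.
\end{theorem}

Thus the attained rates contain an open subset of full measure in $[\beta_*,\infty)^J$, with no restriction on the ratios $\beta_a/\beta_b$. For $SU(3)$, the region of \cite{CKL2} lies in a strip around the diagonal. It is bounded by lines on which the a priori estimate fails, and it was expected in \cite{CL2} to be the full range of existence. Theorem \ref{main} shows that it is not.

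The proof is variational. For $\Lambda=|\beta|$ large we use an approximate solution with $|J|$ concentric domain walls, whose radii are of order $\Lambda$. Moving outwards, one component is switched off at each wall. The walls can be translated against each other at almost no cost, so this configuration is highly degenerate, and we do not try to invert the linearized operator. Instead, a Bogomolny identity along rays shows that, under finitely many linear constraints, the configuration is surrounded by an energy barrier whose height is a large multiple of $\Lambda$. The vortex points break the rotational symmetry of a suitably truncated functional by only $O(\Lambda)$. A Borsuk-Ulam argument then produces a min-max class. Finally, we show that a loss of compactness is described by a piecewise linear function on a tree, and that such functions exist only for $\beta\in\Sigma$. This step needs no quantization of local masses, in contrast with the theory of Toda systems \cite{LWZ,Nie}.

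Several ingredients have earlier sources. First order equations for Chern-Simons domain walls appear in \cite{JLW}, and the picture of an Abelian soliton of large flux as a disc bounded by a wall appears in \cite{BG}. The ordering of the walls is a version of the Langlands combinatorial lemma. The topological argument and the truncation are modelled on the perturbation from symmetry of Bahri and Berestycki \cite{BB} and Rabinowitz \cite{Ra}. We also use Struwe's monotonicity trick \cite{St}, the selection of bubbles as in \cite{LWZ}, and Sinai's argument for billiards in a cone \cite{Si}.

Section 2 contains the a priori estimates. In Section 3 we introduce the approximate solution and establish the barrier. Theorem \ref{main} is proved in Section 4.

\section{Basic Estimates: Compactness}

\subsection{Notation}
Let $\alpha_1,\dots,\alpha_l$ be simple roots in a Euclidean space $\mathfrak h$, with $K_{ba}=2\ip{\alpha_a}{\alpha_b}/|\alpha_b|^2$. Let $\{\omega_a\}$ be the dual basis, and write $\xi_a=\ip{\xi}{\alpha_a}$ for $\xi\in\mathfrak h$. Put
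\[
\rho=\sum_a\omega_a,\quad \omega_J=\sum_{a\in J}\omega_a,\quad N=\sum_aN_a\omega_a,\quad\beta=\sum_{a\in J}\beta_a\omega_a,\quad\Lambda=|\beta| .
\]
Let $P_I$ be the orthogonal projection onto the span of $\{\alpha_a\}_{a\in I}$. The inverse Gram matrix of any set of simple roots has nonnegative entries. Hence $P_I\rho=\sum_{a\in I}h^I_a\alpha_a$ with $h^I_a>0$, and
\begin{equation}\label{pos}
\alpha_a-P_I\alpha_a\in\alpha_a+\sum_{b\in I}[0,\infty)\alpha_b\qquad(a\notin I).
\end{equation}
We set $h_a^I=0$ for $a\notin I$. Since the Lie algebra is simple, $\ip{\omega_a}{\omega_b}>0$ for all $a,b$. A bar denotes the orthogonal projection onto $F=\ker P_S$. The vectors $\bar\alpha_a$ and $\omega_a$ $(a\in J)$ form dual bases of $F$, and $\kappa_a:=\ip{\rho}{\bar\alpha_a}\ge1$.

Let $h_a=2|\alpha_a|^{-2}e^{u_a}$. After adding constants to the $u_a$, we may write $h_b=h^S_be^{u_b}$ for $b\in S$ and $h_a=e^{u_a}$ for $a\in J$. Put $u=\sum u_a\omega_a$, $w=P_Su$, and
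\[
H=\sum_ah_a\alpha_a,\quad s=\sum_ah_a,\quad h_J=\sum_{a\in J}h_a,\quad\mu_a=\ip{\rho-H}{\alpha_a},\quad V(u)=\tfrac12|\rho-H|^2 .
\]
Then $\nabla V=-\sum h_a\mu_a\alpha_a$, and \eqref{cs} reads $\Delta u=\nabla V(u)+4\pi\sum_{a,j}\omega_a\delta_{p^a_j}$. We also use
\[
V_0(u):=V(u)-\tfrac12|\bar\rho|^2=\tfrac12|H-P_S\rho|^2-\sum_{a\in J}\kappa_ah_a .
\]

Fix $R_0>1+\max|p^a_j|$ and a smooth radial function $\lambda$ equal to $\ln|x|$ for $|x|\ge1$. The functions
\[
u_{\bf p}=2\sum_{a,j}\omega_a\big(\ln|x-p^a_j|-\lambda(x-p^a_j)\big),\qquad g_1=2\sum_{a,j}\omega_a\big(\Delta\lambda(x-p^a_j)-\Delta\lambda(x)\big)
\]
are supported in $B_{R_0}$, and $\int g_1=0$. Unless stated otherwise, the positive constants $c,C$ depend only on $K$, $S$ and the vortex points.

\subsection{A perturbed system}
We need estimates for solutions of type $(S,\beta)$ of
\begin{equation}\label{pert}
\Delta u=\chi\nabla V(u)+f+4\pi\sum_{a,j}\omega_a\delta_{p^a_j}.
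\end{equation}
We always assume that $0\le\chi\le1$ and $|f|\le1+\sup|g_1|$, and that outside $B_{R_0}$ we have $f=0$ and $\chi$ is a constant in $[\frac12,1]$.

The zeros of $\sum h_a\mu_a^2$ in $[0,\infty)^l$ are the points $h^I$. Fix $\delta>0$, small compared with their mutual distances. Where $|x|>R_0$ and $|h-h^S|\le\delta$, we have $\mu_a\ge\frac12$ for $a\in J$, and
\[
\Delta w=\chi\mathcal A^2w+O(|w|^2+h_J),\qquad \mathcal Aw:=\sum_{b\in S}h^S_bw_b\alpha_b .
\]
Since $\mathcal A$ is positive definite on the range of $P_S$, Kato's inequality gives $\Delta|w|\ge c|w|-Ch_J$ there. Let $d$ be the distance to a finite set $\{z_i\}$ containing $0$. Suppose that $|h-h^S|\le\delta$ and $h_J=O(d^{-2})$ where $d$ is large. Comparison with a multiple of $\sum_i|x-z_i|^{-2}$ and interior estimates yield
\begin{equation}\label{wdec}
|w|+|\nabla w|=O(d^{-2})\quad\mbox{where $d$ is large.}
\end{equation}
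In particular this holds for each solution with $d=|x|$. By Liouville's theorem,
\begin{equation}\label{rep}
\bar u(x)=c_u-2\int\ln|x-x'|\,d\nu(x'),\qquad \nu=-\frac{\Delta\bar u}{4\pi},\qquad\nu(\R^2)=\beta,
\end{equation}
with $c_u\in F$. Pairing the last equality with $\omega_a$, we get
\begin{equation}\label{flux}
\int\chi h_a\mu_a=4\pi\ip{\beta+N}{\omega_a}+\int\ip f{\omega_a}\qquad(a\in J).
\end{equation}

\begin{lemma}\label{basic}
Every solution of \eqref{pert} of type $(S,\beta)$ satisfies $s\le C$ and
\begin{equation}\label{energy}
\int\sum_ah_a\big(|\nabla u_a|^2+\chi\mu_a^2\big)\le C\Lambda .
\end{equation}
Moreover, there is a constant $C_1$ independent of $\beta$ such that
\[
\mathcal G(u):=\int\ip{g_1}{u-u_{\bf p}}+\int_{B_{R_0}}V(u)\quad\mbox{satisfies}\quad|\mathcal G(u)|\le C_1\Lambda .
\]
\end{lemma}
\begin{proof}
We have
\[
\Delta s=\sum h_a|\nabla u_a|^2+\chi\sum h_a\mu_a(\mu_a-1)+\ip Hf,\qquad-\sum h_a\mu_a=|H|^2-s .
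\]
Outside $B_{R_0}$ this gives $\Delta s\ge cs^2-C$, so $s\le C$ for $|x|\ge R_0+1$ by the Keller-Osserman estimate. It also gives $\Delta\ln s\ge-C$ wherever $s>0$. The maximum principle in $B_{R_0+1}$ now shows that $s\le C$ everywhere. Integrating $\Delta(s-\ip\rho u)$ and using \eqref{wdec} and \eqref{rep}, we find that the integral in \eqref{energy} equals $4\pi\ip\rho{\beta+N}+\int\ip{\rho-H}f$. This proves \eqref{energy}.

Let $\eta_\delta$ be the product of two cut-off functions. The first is a function of $x$ which is $0$ on $B_{R_0}$ and $1$ outside $B_{R_0+1}$. The second is a function of $h(x)$ which is $1$ for $|h-h^S|\le\delta/2$ and $0$ for $|h-h^S|\ge\delta$. On the transition set of the second factor, $\sum h_a\mu_a^2\ge c$. Hence $\int|\nabla\eta_{\delta/2}|\le C\Lambda$ by \eqref{energy}. The Sobolev inequality for $1-\eta_{\delta/2}$ shows that $\{\eta_\delta\ne1\}$ has area at most $C\Lambda^2$.

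Solve $\Delta\psi=g_1$ with $|\psi|\le C(1+|x|)^{-1}$ and $|\nabla\psi|\le C(1+|x|)^{-2}$. Then
\[
\int\ip{g_1}{u-u_{\bf p}}=\int(1-\eta_\delta)\ip\psi{\Delta(u-u_{\bf p})}+\int\eta_\delta\ip\psi{\Delta\bar u}-\int\ip{\nabla(\eta_\delta\psi)}{\nabla w}.
\]
The first term is $O(\Lambda)$ by the area bound, since $|\Delta(u-u_{\bf p})|\le C$. Where $\eta_\delta\neq0$, each of $|\Delta\bar u|$, $|\nabla w|^2$ and $|\nabla h|^2$ is bounded by a constant times the integrand of \eqref{energy}. So the other two terms are $O(\Lambda)$ as well.
\end{proof}

\subsection{Limit trees}
Consider a finite rooted tree with a distinguished leaf $o$ and an additional infinite edge issuing from the root. Suppose that it carries a height function $t$, which is zero at the leaves and increases strictly towards infinity. Suppose also that each edge $e$ carries a vector $m_e\in F$, equal to $\beta$ on the infinite edge, and that $y$ is a continuous $F$-valued function with $dy/dt=-2(m_e-\omega_J)$ on $e$. At a vertex $v$, let $q_v=m_{\rm out}-\sum m_{\rm in}$, with $\bar N$ added if $v=o$. Write
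\[
q_v=\sum_{a\in J}q_v^a\bar\alpha_a,\qquad Q(m)=|m|^2-2\ip{\omega_J}m .
\]
We call these data a \emph{limit tree} for $\beta$ if the following conditions hold.
\begin{enumerate}
\item[(T1)] $y_a\le0$ everywhere, for all $a\in J$.
\item[(T2)] $q^a_v=0$ unless $y_a(v)=0$, and $q_v^a\ge0$ if $v$ is not a leaf.
\item[(T3)] $Q(m_{\rm out})=\sum Q(m_{\rm in})$ if $v$ is not a leaf.
\item[(T4)] $q_v\ne0$ for some $v\ne o$. If $N=0$, then $o$ is the only leaf.
\end{enumerate}

\begin{lemma}\label{null}
The set of $\beta$ which have a limit tree with a given number of vertices lies in the zero set of a nonzero polynomial.
\end{lemma}
\begin{proof}
Let $\gamma$ be the constant value of $y+2t(\beta-\omega_J)$ on the infinite edge, and let $T$ exceed the heights of all vertices. Take any vectors $\dot m_e\in F$. Let $\dot\beta$ be the one on the infinite edge, and let $\dot q_v=\dot m_{\rm out}-\sum\dot m_{\rm in}$. Summation by parts gives
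\begin{equation}\label{parts}
2\int_0^T\Big(\sum_{e\ni t}\ip{m_e-\omega_J}{\dot m_e}-\ip{\beta-\omega_J}{\dot\beta}\Big)dt=\sum_v\ip{y(v)}{\dot q_v}-\ip\gamma{\dot\beta},
\end{equation}
where $e\ni t$ means that $e$ crosses the height $t$. By (T3),
\begin{equation}\label{level}
\sum_{e\ni t}Q(m_e)=Q(\beta).
\end{equation}

We claim that $\gamma\ne0$. Taking $\dot m_e=m_e$ and using (T2) and \eqref{level}, we obtain
\[
\ip\gamma\beta=2\sum_vt_v\sum_{a\in J}q_v^a-\sum_{a\in J}y_a(o)\ip{\omega_a}N .
\]
All terms on the right are nonnegative. If $\gamma=0$, then $q_v=0$ except at the leaves. By (T4) there is then a second leaf, so $N\neq0$, and therefore $y(o)=0$. Moreover \eqref{level} becomes $\sum_{e\ni t}|m_e|^2=|\beta|^2$. Since $y(o)=\gamma=0$, the average of $m_e$ along the path from $o$ to the height $T$ is $\beta$. It follows that $m_e=\beta$ on this path and $m_e=0$ elsewhere. This contradicts (T4).

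Now fix the combinatorial tree and the sets $\{a:y_a(v)=0\}$. The corresponding limit trees form a semialgebraic set, which is a finite union of smooth manifolds \cite{BCR}. Let $(\dot m_e)$ come from a tangent vector to one of them. Differentiating \eqref{level} shows that the left side of \eqref{parts} vanishes, and (T2) gives $\ip{y(v)}{\dot q_v}=0$. Thus $\ip\gamma{\dot\beta}=0$, so the projection to $\beta$ is nowhere a submersion. Its image is semialgebraic, and it has measure zero by Sard's theorem. Such a set lies in the zero set of a nonzero polynomial.
\end{proof}

Let $\Sigma$ be the set of $\beta\in(1,\infty)^J$ which have a limit tree with at most $C_2\Lambda$ vertices, where $C_2$ is the constant produced in the next proof. By Lemma \ref{null}, it has the property stated in Theorem \ref{main}.

\begin{proposition}\label{compact}
Let $\beta\notin\Sigma$. Let $u^n$ be solutions of \eqref{pert} of type $(S,\beta)$, with $\chi_n\to1$ outside $B_{R_0}$ and $\int f_n\to0$. If $N=0$, assume that they are radial. Then, along a subsequence, $u^n-u_{\bf p}+2\beta\lambda$ is bounded in $L^\infty(\R^2)$, and $w^n\to0$ at infinity uniformly in $n$.
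\end{proposition}
\begin{proof}
We drop the index $n$ from $u$ and $h$, and pass to subsequences freely. The constants $R_*,c',C'$ may depend on the sequence, but not on $n$.

\smallskip\noindent{\it Step 1. Centers.}
Outside $B_{R_0+1}$, the bounds $u_a\le C$ and $|\Delta u_a|\le C$ give $|\nabla u_a|\le C(1+|u_a|)$ by Harnack's inequality. Hence $|\nabla h|\le C$ there. So at each point there where $h$ is at distance at least $\delta$ from all the $h^I$, the unit disc carries at least $c$ of the integral \eqref{energy}. We may therefore choose centers $z_0=0,z_1^n,z_2^n,\dots$, whose mutual distances tend to infinity, and $R_*\ge2R_0$, such that $h$ is within $\delta$ of some $h^I$ on $\{d\ge R_*\}$. Here $d$ is the distance to the set of centers. This region is connected, so $|h-h^S|\le\delta$ on it. Then \eqref{energy} and \eqref{flux} give
\begin{equation}\label{mass}
c'\le\int h_a\le C'\qquad(a\in J).
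\end{equation}

If $\max d^2h_J\to\infty$, let $x_n$ be a maximum point and put $\e_n=h_J(x_n)^{-1/2}$. Then $d(x_n)\to\infty$ and $\e_n=o(d(x_n))$. On $B_{2\e_n}(x_n)$, $w$ is bounded and $|\Delta\bar u|\le Ch_J\le C\e_n^{-2}$. By the mean value inequality and Jensen's inequality, $\int_{B_{\e_n}(x_n)}h_J\ge c$. We add $x_n$ to the centers and repeat. A later center cannot lie in $B_{2\e_n}(x_n)$, where $d^2h_J$ is now bounded. So the selected discs are disjoint, and by \eqref{energy} the process stops with at most $C\Lambda$ centers in all. After enlarging $R_*$, we obtain from \eqref{wdec} and \eqref{rep} that
\begin{equation}\label{point}
h_J+|w|+|\nabla w|\le C'd^{-2},\qquad|\nabla\bar u|\le C'd^{-1}\qquad\mbox{on }\{d\ge R_*\}.
\end{equation}

Every center $z_i\ne z_0$ satisfies $\int h_J\ge c'$ over some disc around it of radius $o(|z_i|)$. It remains to see this for the centers of the first kind. Outside $B_{R_0}$,
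\[
\Delta\Big(\sum_{b\in S}h_b-\ip\rho w\Big)\ge\frac12\sum_{b\in S}h_b\mu_b^2-Ch_J .
\]
Integrating over $B_r(z_i)$ and using \eqref{point}, we get $c\le C'/r+C\int_{B_r(z_i)}h_J$. It suffices to take $r$ large and fixed. For radial solutions, rotating such a disc would contradict \eqref{mass}. So in that case $z_0$ is the only center.

\smallskip\noindent{\it Step 2. The largest scale.}
Fix a small $\e_0>0$. Let $L_n$ be the least number $L\ge2\max(R_*,\max_i|z_i|)$ with $\int_{|x|>L}h_J\le\e_0$. For $r\ge L_n$, the vector $\nu_n(B_r)$ is within $C\e_0$ of $\beta$. Since $\beta_a>1$, taking circular means of $\bar u$ and using \eqref{point} yields
\begin{equation}\label{tail}
h_J\le C'|x|^{-2}(L_n/|x|)^{c'}\qquad(|x|\ge L_n).
\end{equation}
If $L_n$ is bounded, then $z_0$ is the only center. By \eqref{rep}, \eqref{point}, \eqref{tail} and the maximum principle in $B_{R_*}$, the function $u-u_{\bf p}+2\beta\lambda-c_u$ is uniformly bounded. Then \eqref{mass} bounds $c_u$, and the proposition follows.

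Suppose instead that $T_n=\ln L_n\to\infty$. By Step 1 and the definition of $L_n$,
\begin{equation}\label{far}
\int_{|x|\ge L_n/4}h_J\ge c' .
\end{equation}
We shall construct a limit tree, which is a contradiction.

\smallskip\noindent{\it Step 3. The tree.}
Let $t_{ij}=\lim T_n^{-1}\ln|z_i-z_j|$ for $i\neq j$. Form a tree $\mathcal T$ from the half-lines $\{i\}\times[0,\infty)$ by identifying $(i,t)$ with $(j,t)$ when $t\ge t_{ij}$, and let $o=(0,0)$. Define $\pi_n(x)=(i,T_n^{-1}\ln^+d(x))$, where $z_i$ is a center nearest to $x$. The images of $h_a\,dx$ $(a\in J)$ and $\nu_n$ under $\pi_n$ converge weakly to measures $\sigma_a$ and $\nu$. By \eqref{tail}, these are supported at heights at most $1$, and $\nu(\mathcal T)=\beta$. We have
\[
\nu=\sum_{a\in J}\nu^a\bar\alpha_a-\bar N\delta_o,\qquad|\nu^a|\le C\sigma_a,\qquad\nu^a=\frac{\kappa_a}{4\pi}\sigma_a\ \mbox{ off the leaves}.
\]

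Let $\xi\vee\xi'$ be the height of the lowest point of $\mathcal T$ lying above both $\xi$ and $\xi'$. Suppose that $d(x)\ge R_*$ and $|x-x'|\ge d(x)/2$, and let $z_i,z_j$ be the centers nearest to $x,x'$. Then $|x-x'|$ is comparable to $\max(d(x),d(x'),|z_i-z_j|)$, so
\[
\ln|x-x'|=T_n\big(\pi_n(x)\vee\pi_n(x')\big)+o(T_n).
\]
On the remaining disc $|x-x'|<d(x)/2$, the integral of $|\ln(|x-x'|/d(x))|$ against $|\nu_n|$ is bounded, by \eqref{point}. Thus \eqref{rep} gives
\[
\bar u(x)=c_u-2T_n\int\big(\pi_n(x)\vee\xi'\big)\,d\nu(\xi')+o(T_n)
\]
uniformly for $d(x)\ge R_*$ and $|x|\le L_n^2$. On $\{d\le R_*\}$, each $u_a$ exceeds its maximum on the boundary of the disc by at most $C'$, since $\Delta u_a\ge-C$. Hence $c_u/T_n$ is bounded, by $s\le C$, \eqref{mass} and \eqref{tail}. Let $\gamma$ be its limit, and put
\[
y(\xi)=\gamma+2t(\xi)\,\omega_J-2\int(\xi\vee\xi')\,d\nu(\xi').
\]
Then $dy/dt=-2(m-\omega_J)$, where $m(\xi)$ is the $\nu$-measure of the subtree below $\xi$. In the region above we have $\ln(d^2h_a)=T_ny_a(\pi_n(x))+o(T_n)$. So \eqref{point} gives (T1), and $\sigma_a$ is supported in $\{y_a=0\}$.

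\smallskip\noindent{\it Step 4. The Pohozaev identity.}
Call $\xi=(i,t)$ regular if $t>0$ and $\xi$ is neither a branch point nor an atom of $\sum\sigma_a$. Put $D_n(\xi)=B_{L_n^t}(z_i)$, taking $i=0$ when possible. For regular $\xi$, the integral of $h_J$ tends to zero over every annulus of bounded modulus around $\partial D_n(\xi)$. By \eqref{point} and \eqref{rep}, we have on this circle, of radius $r$,
\[
r^2V_0\to0,\qquad r\partial_ru\to-2m(\xi),\qquad\partial_\vartheta u\to0 .
\]
Therefore
\[
\mathcal P(\xi):=r\int_{\partial D_n(\xi)}\Big(\frac12|\partial_ru|^2-\frac1{2r^2}|\partial_\vartheta u|^2-\chi V_0\Big)\longrightarrow4\pi|m(\xi)|^2 .
\]
The Pohozaev identity says that $\mathcal P(\xi)=-2\chi\int_{D_n(\xi)\setminus B_{R_0}}V_0$, plus a term independent of $\xi$ if the disc is centered at $0$. Let $\xi_1,\xi_2,\dots$ be regular points below $\xi$ such that each leaf below $\xi$ is below exactly one of them. On $D_n(\xi)\setminus\bigcup D_n(\xi_i)$, the integral of $|H-P_S\rho|^2$ tends to zero by \eqref{point}. Subtracting the identities, we obtain
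\[
|m(\xi)|^2-\sum|m(\xi_i)|^2=2\ip{\omega_J}{m(\xi)-\textstyle\sum m(\xi_i)},
\]
that is, $Q(m(\xi))=\sum Q(m(\xi_i))$. In particular, $|y'|$ is constant on each edge of $\mathcal T$.

\smallskip\noindent{\it Step 5. Finitely many corners.}
On an edge, $y''=-2\sum\nu^a\bar\alpha_a$, where $\nu^a$ is supported in $\{y_a=0\}$, and $|y'|$ is constant. We show that such a curve is piecewise affine with at most $C$ corners, by induction on the number of vectors $\bar\alpha_a$ which occur. The component of $y$ orthogonal to these vectors is affine, so we may discard it. Since $\ip y{y''}=0$, we have $|y|^2=|y'|^2(t-t_0)^2+b^2$ for some $t_0$ and $b\ge0$, unless $y$ is constant. If $b=0$, there is at most one corner. Otherwise the curve $y/|y|$ has length at most $\pi$. The edge then splits into at most $C$ intervals, on each of which one of the $y_a$ has no zero, and the induction hypothesis applies.

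Adding the corners as vertices, we get a tree with at most $C_2\Lambda$ vertices which satisfies (T1)--(T3). By \eqref{far}, some $\sigma_a$ has mass away from $o$. If it has mass off the leaves, then (T4) holds. Otherwise $y_a(v)=0$ at a leaf $v\ne o$. Then (T1) forces $\ip{m_{\rm out}}{\bar\alpha_a}\ge1$, so $q_v\neq0$. Hence $\beta\in\Sigma$, a contradiction.
\end{proof}

\section{Basic Estimates: Approximate Solutions}

In this section $\Lambda$ is large.

\subsection{Function spaces}
Let $X$ be the Hilbert space of $v\in H^1_{loc}(\R^2;\mathfrak h)$ with
\[
\|v\|_X^2=\|\nabla v\|_2^2+\|P_Sv\|_2^2+\int_{B_1}|v|^2<\infty .
\]
To $v\in X$ we always associate $u=u_{\bf p}-2\beta\lambda+v$. Let $[\psi]$ denote the mean of $\psi$ over $B_1$. The Moser-Trudinger inequality gives, for each $\e>0$,
\begin{equation}\label{MT}
\int e^\psi(1+|x|)^{-2-\e}\le C_\e\exp\big([\psi]+C_\e\|\nabla\psi\|_2^2\big).
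\end{equation}
It also gives $e^{|P_Sv|}-1\in L^q(\R^2)$ for $2\le q<\infty$. Hence, with $g_0=2(\beta+N)\Delta\lambda$, the functionals $\mathcal G(u)$ and
\[
\E_0(v)=\frac12\int|\nabla v|^2+\int\ip{g_0}v+\int_{|x|>R_0}V_0(u)+{\rm const}
\]
are of class $C^1$ on $X$. The constant is fixed in \eqref{split} below. The functional $\E_0$ is invariant under rotations, and \eqref{cs} is the Euler-Lagrange equation of $\E_0+\mathcal G$.

\subsection{The concentric walls}
Let $k=|J|$ and $I_0=S$. Given $I_{j-1}$, choose $a_j\notin I_{j-1}$ to maximize
\[
\frac{2\ip\beta{\alpha_a-P_{I_{j-1}}\alpha_a}}{\ip\rho{\alpha_a-P_{I_{j-1}}\alpha_a}},
\]
and call the maximum $R_j$. Put $I_j=I_{j-1}\cup\{a_j\}$. Let $e_j$ be the unit vector in the direction of $\alpha_{a_j}-P_{I_{j-1}}\alpha_{a_j}$, and let $\rho_j=\ip\rho{e_j}>0$. Then $e_1,\dots,e_k$ is an orthonormal basis of $F$, and $2\beta=\sum\rho_jR_je_j$.

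By \eqref{pos}, for $a\notin I_j$ the vector $\alpha_a-P_{I_j}\alpha_a$ is the sum of $\alpha_a-P_{I_{j-1}}\alpha_a$ and a nonnegative multiple of $e_j$. Hence $R_{j+1}\le R_j$. Since $e_k$ is a positive multiple of $\omega_{a_k}$, we obtain
\[
C\Lambda\ge R_1\ge\dots\ge R_k\ge c\Lambda .
\]
Put $r_-=R_k/3$ and $r_+=2R_1$. Define
\begin{gather*}
U(r)=-\sum_j\rho_jR_j\ln^+(r/R_j)\,e_j,\qquad\theta(r)=P_S\rho+\sum_j\rho_j\min(1,R_j/r)\,e_j,\\
I(r)=S\cup\{a_j:R_j>r\},\qquad H^*(r)=P_{I(r)}\rho,\qquad\eta(r)=\rho-\theta(r).
\end{gather*}
Our approximate solution is $U$. We have $U'=H^*-\theta$ and $(r\theta)'=H^*$, and $U_a=\eta_a=0$ for $a\in I(r)$. For $a=a_j$ and $R_j<r\le r_+$,
\begin{equation}\label{prof}
c(r-R_j)\le r\eta_a\le C(r-R_j),\qquad c(r-R_j)\le-U_a\le C(r-R_j).
\end{equation}
Indeed, let $\alpha^\perp=\alpha_a-P_{I(r)}\alpha_a$. By \eqref{pos}, $(r\eta_a)'=\ip\rho{\alpha^\perp}\in[1,C]$. Moreover, $-U_a'$ equals both $2\ip\beta{\alpha^\perp}/r\ge0$ and $\ip\rho{\alpha^\perp}-\eta_a$, and the latter is at least $\frac12$ while $r-R_j\le c\Lambda$. In particular,
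\begin{equation}\label{ext}
U_a(r)\le-c\Lambda-2\beta_a\ln(r/r_+)\qquad(r\ge r_+,\ a\in J).
\end{equation}

\subsection{Estimates along a ray}
For $u\in H^1((r_-,r_+);\mathfrak h)$, let $\phi=u-U$, $\phi^\sharp=\sup|\phi|$, and
\[
\mathcal I(u)=\int_{r_-}^{r_+}\Big(\frac12|u'|^2+V(u)-\frac{|\rho|^2-|\theta|^2}2\Big)r\,dr+2\ip\beta{u(r_+)} .
\]
We use two expressions for $\mathcal I$. Expanding around $U$ gives
\[
\mathcal I(u)=\frac12\int|\phi'|^2r\,dr+\sum_j\rho_jR_j\ip{\phi(R_j)}{e_j}+\int\Big(V(u)-\frac12|\rho-H^*|^2\Big)r\,dr .
\]
Since $V\ge\frac12|(1-P_{I(r)})(\rho-H)|^2$, the last bracket is at least $-C\sum_{a\notin I(r)}\min(h_a,1)$. So \eqref{prof} yields
\begin{equation}\label{crude}
\mathcal I(u)\ge\frac12\int|\phi'|^2r\,dr-C\Lambda(\phi^\sharp+1).
\end{equation}

For the second expression, let $D=u'+\theta-H$. Then
\[
\frac12|u'|^2+V-\frac{|\rho|^2-|\theta|^2}2=\frac12|D|^2+s'-\ip{u'}\theta-\ip\eta H .
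\]
Multiply by $\varpi(r)=\min(r,2(r-r_-))$ and integrate by parts. We have $(\varpi\theta)'=\varpi'H^*$ and $r_+\theta(r_+)=r_+P_S\rho+2\beta$. This gives
\begin{equation}\label{bog}
\begin{aligned}
\mathcal I(u)={}&\int\Big(\frac\varpi2|D|^2+(r-\varpi)\big(\tfrac12|u'|^2+V\big)\Big)dr-\int\nn\,dr\\
&+r_+\big(s-\ip u{P_S\rho}\big)(r_+),
\end{aligned}
\end{equation}
where
\[
\nn=\varpi'\sum_{a\in I(r)}\big(h_a-h_a^{I(r)}u_a\big)+\sum_{a\notin I(r)}(1+r\eta_a)h_a .
\]
The unfavorable term $\nn$ is controlled by the growth of $|\phi|^2$. We have $\phi'=D+H-H^*$, and we put
\[
\mm=\ip\phi{H-H^*}=\sum_{a\in I(r)}u_a\big(h_a-h^{I(r)}_a\big)+\sum_{a\notin I(r)}(u_a-U_a)h_a .
\]
Each $h_a$ is a fixed multiple of $e^{u_a}$. Comparing term by term and using \eqref{prof}, we find
\begin{equation}\label{mn}
\widetilde\mm:=\mm+C\ge c\big(|\nn|+|P_{I(r)}\phi|\big),\qquad\mbox{and}\qquad\mm\le C(\nn+C)\ \mbox{ where }s\le C.
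\end{equation}

For a small constant $\e>0$, put $r_j=R_j+\e\Lambda$ and define $\ell(u)\in\R^k$ by
\[
\ell_j(u)=\frac1{\e\Lambda}\int_{r_j}^{r_j+\e\Lambda}\ip\phi{e_j}\,dr .
\]

\begin{lemma}\label{ray}
One can fix $\e>0$, independently of $\beta$, so that for large $\Lambda$ and all $u$,
\[
\mathcal I(u)\ge c(\phi^\sharp)^2-C|\ell(u)|^2-C\Lambda-C\Lambda^{-6}(\phi^\sharp)^8 .
\]
\end{lemma}
\begin{proof}
Once $\e$ is fixed, the case $\phi^\sharp>\e^2\Lambda$ follows from \eqref{crude}. Assume that $\phi^\sharp\le\e^2\Lambda$. The constants below do not depend on $\e$.

Put $r_0=r_+$ and $r_{k+1}=r_-$. On $(r_{j+1},r_j]$, for $0\le j\le k$, let $Y=P_{I_j}\phi$. On this interval $I(r)\subset I_j$, and $h_a\le Ce^{-c\e\Lambda}$ for $a\notin I_j$ by \eqref{prof}. Consequently,
\begin{equation}\label{free}
\ip{\phi'}{e_j}=\ip D{e_j}+O(e^{-c\e\Lambda})\qquad(r>r_j,\ 1\le j\le k),
\end{equation}
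and on each interval
\[
\tfrac12(|Y|^2)'=\ip YD+\mm+O(\Lambda e^{-c\e\Lambda}).
\]
When $r$ decreases through $r_j$, $|Y|^2$ increases by $\ip{\phi(r_j)}{e_j}^2$. By \eqref{free}, this is at most $3\ell_j^2+3\e\Lambda\|D\|_2^2+1$. Integrating backwards from $r_+$, we get
\[
\sup|Y|^2+\int\widetilde\mm\le C\Big(|w(r_+)|^2+|\ell|^2+\e\Lambda\|D\|_2^2+\Lambda+\int|Y||D|\Big).
\]
Let $Z=\bigcup_{j=1}^k[R_j,r_j]$. Outside $Z$ we have $Y=P_{I(r)}\phi$, so $|Y|\le C\widetilde\mm$ by \eqref{mn}. Hence
\[
C|Y||D|\le\tfrac12\widetilde\mm+C|Y||D|^2\le\tfrac12\widetilde\mm+C\e^2\Lambda|D|^2\quad\mbox{outside }Z.
\]
Since $|Z|\le k\e\Lambda$, we also have $C\int_Z|Y||D|\le\frac12\sup|Y|^2+C\e\Lambda\|D\|^2_2$. Put $B=\Lambda\|D\|_2^2+\Lambda|w(r_+)|$. As $|w(r_+)|\le\e^2\Lambda$, we conclude that
\begin{equation}\label{Y}
\sup|Y|^2+\int\widetilde\mm\le C(\e B+|\ell|^2+\Lambda).
\end{equation}
Together with \eqref{free}, this gives $(\phi^\sharp)^2\le C(B+|\ell|^2+\Lambda)$.

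Where $\varpi\ne r$ we have $\theta=\rho$, and so $\frac12|u'|^2+V\ge\frac14|D|^2$. Thus the first integral in \eqref{bog} is at least $c\Lambda\|D\|_2^2$. The boundary term is at least $c\Lambda|w(r_+)|$, because $e^t-t\ge|t|$. By \eqref{mn} and \eqref{Y},
\[
\mathcal I(u)\ge(c-C\e)B-C|\ell|^2-C\Lambda .
\]
The lemma follows on choosing $\e$ small.
\end{proof}

\subsection{The energy barrier}
For $v\in X$, let $\phi=u-u_{\bf p}-U$ and $\Omega=\{r_-<|x|<r_+\}$. We regard $\mathcal I$, $\ell$ and $\phi^\sharp$ as functions of the angle $\vartheta$. Integrating by parts in $B_{r_+}$ and choosing the constant in $\E_0$ suitably, we have
\begin{equation}\label{split}
\E_0(v)=\int_0^{2\pi}\mathcal I\,d\vartheta+\frac12\int_\Omega\frac{|\partial_\vartheta\phi|^2}{r^2}+\E_{\rm in}+\E_{\rm out},
\end{equation}
where
\begin{align*}
\E_{\rm in}&=\frac12\int_{B_{r_-}}|\nabla\phi|^2+\int_{B_{r_-}\setminus B_{R_0}}V(u)+2\int\ip N\phi\Delta\lambda,\\
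\E_{\rm out}&=\int_{|x|>r_+}\Big(\frac12|\nabla\phi|^2+V_0(u)\Big).
\end{align*}
For an integer $M$, let $\Psi(v)\in\R^k\oplus(\mathbb C^k)^M$ consist of the Fourier coefficients of $\ell(\vartheta)$ of orders $0,1,\dots,M$. For $A\ge1$, let
\[
\|\phi\|_\Omega^2=\int_\Omega\Big(|\nabla\phi|^2+\frac{|\phi|^2}{\Lambda^2}\Big),\qquad
\mathcal N(v)=\max\Big\{\frac{\|\phi\|^2_\Omega}{\Lambda^{8/5}},\ \frac1{A\Lambda}\int_{|x|>r_+}|\nabla\phi|^2\Big\}.
\]
The map $\Psi$ is continuous and equivariant under rotations, and $\mathcal N$ is continuous and invariant.

\begin{proposition}\label{barrier}
There are constants $M$ and $C_3$ with the following property. Let $A>4C_3$, and let $\min\beta_a$ be sufficiently large depending on $A$. If $\Psi(v)=0$, then
\[
\E_0(v)\ge-C_3\Lambda\ \mbox{ when }\mathcal N(v)\le1,\qquad\E_0(v)>\tfrac14A\Lambda\ \mbox{ when }\mathcal N(v)=1 .
\]
\end{proposition}
\begin{proof}
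Assume that $\Psi(v)=0$ and $\mathcal N(v)\le1$. We first treat $\E_{\rm out}$, using $V_0\ge-C\sum_{a\in J}\min(h_a,1)$. The mean of $\phi$ over the annulus $\{2^ir_+<|x|<2^{i+1}r_+\}$ is at most $C\Lambda^{4/5}+C\sqrt{(i+1)A\Lambda}$ in norm. For $0<\kappa\le1$ we have $\min(h_a,1)\le e^{\kappa u_a}$. By \eqref{ext} and the Moser-Trudinger inequality on these annuli, $\int_{|x|>r_+}\min(h_a,1)$ is at most
\[
C\Lambda^2\sum_{i\ge0}4^i\exp\Big(\kappa\big(-c\Lambda-\beta_ai+C\Lambda^{4/5}+C\sqrt{(i+1)A\Lambda}+C\kappa A\Lambda\big)\Big).
\]
Take $\kappa$ to be a small multiple of $1/A$, and use $C\sqrt{(i+1)A\Lambda}\le\frac c4\Lambda+CA(i+1)$. If $\min\beta_a$ exceeds a large multiple of $A$, this bound tends to zero as $\Lambda\to\infty$. Hence $\E_{\rm out}\ge\frac12\int_{|x|>r_+}|\nabla\phi|^2-1$.

Next, the mean of $\phi$ over $B_1$ differs from its mean over $\partial B_{r_-}$ by at most $C\sqrt{\ln\Lambda}\,\|\nabla\phi\|_{L^2(B_{r_-})}$. Since $V\ge0$, it follows that $\E_{\rm in}\ge-C\int\phi^\sharp d\vartheta-C\ln\Lambda$.

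On each ray, $(\phi^\sharp)^8\le C\int(\Lambda^{-1}|\phi|^8+|\phi|^7|\partial_r\phi|)\,dr$. The Sobolev inequality gives $\int(\phi^\sharp)^8d\vartheta\le C\|\phi\|_\Omega^8\le C\Lambda^{32/5}$. Since $\Psi(v)=0$, Wirtinger's inequality gives
\[
\int|\ell|^2d\vartheta\le\frac C{M^2}\int_\Omega\frac{|\partial_\vartheta\phi|^2}{r^2}.
\]
We fix $M$ so large that this term is absorbed in \eqref{split}. Lemma \ref{ray} then yields
\[
\E_0(v)\ge c\int(\phi^\sharp)^2d\vartheta+\frac12\int_{|x|>r_+}|\nabla\phi|^2-C_3\Lambda ,
\]
which proves the first assertion.

If also $\E_0(v)\le A\Lambda/4$, it follows that $\int_{|x|>r_+}|\nabla\phi|^2<A\Lambda$ and $\int(\phi^\sharp)^2d\vartheta\le CA\Lambda$. Inserting \eqref{crude} in \eqref{split}, we obtain $\|\phi\|_\Omega^2\le CA\Lambda^{3/2}<\Lambda^{8/5}$. Thus $\mathcal N(v)<1$.
\end{proof}

In the $k$ radial directions detected by $\ell$, the energy goes down.

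\begin{proposition}\label{family}
Let $A_1\ge1$, and let $\Lambda$ be large depending on $A_1$. There is a continuous family of radial functions $v^\zeta\in X$, for $\zeta\in F$ with $|\zeta|^2\le A_1\Lambda$, such that
\[
\E_0(v^\zeta)\le C\Lambda-c|\zeta|^2,\qquad\mathcal N(v^\zeta)<1,\qquad|\ell_j-\ip\zeta{e_j}|\le1 .
\]
The constants $c,C$ do not depend on $A_1$.
\end{proposition}
\begin{proof}
For $r\ge r_+$ put $u=U+\zeta$. On $[r_-,r_+]$ solve the equation $u'=H(u)-\theta$, that is $D=0$, backwards from $r_+$. Since $s'=\ip H{H-\theta}\ge cs^2-Cs$, we have $s\le C$, and the solution exists on the whole interval.

Since $\frac12(|\phi|^2)'=\mm\ge-C$, we have $(\phi^\sharp)^2\le|\zeta|^2+C\Lambda$. So \eqref{free} holds, and it gives the estimate for $\ell_j$. For $r<R_k$, \eqref{mn} reads $\frac12(|u|^2)'\ge c|u|-C$. As $r$ decreases, $|u|$ therefore decreases at a definite rate until it is bounded by $C$. Hence $|u|\le C$ on $[r_-,2r_-]$.

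On $[r_--1,r_-]$ we interpolate $\phi$ linearly to the constant at which $V$ vanishes, and we keep this value for smaller $r$. This defines $v^\zeta$. We have $\E_{\rm in}\le C\Lambda$, and $\E_{\rm out}\le1$ by \eqref{ext}.

In \eqref{bog}, the boundary term is at most $C\Lambda$. So is the first integral, because $\frac12|u'|^2+V=(s-\ip u\rho)'$ on $[r_-,2r_-]$. Finally, $\int\mm=\frac12(|\zeta|^2-|u(r_-)|^2)$, so \eqref{mn} gives $\int\nn\ge c|\zeta|^2-C\Lambda$. This proves the energy bound. By \eqref{crude}, $\|\phi\|^2_\Omega\le CA_1\Lambda^{3/2}$. Since $\phi$ is constant outside $B_{r_+}$, we get $\mathcal N(v^\zeta)<1$.
\end{proof}

\section{Existence of Solutions}

We now prove Theorem \ref{main}. Let $C_1$ be the constant of Lemma \ref{basic}. Choose $\Theta\in C^1(\R)$ with $0\le\Theta'\le1$, $|\Theta|\le2C_1\Lambda$, and $\Theta(t)=t$ for $|t|\le C_1\Lambda$. Put
\[
\E(v)=\E_0(v)+\Theta(\mathcal G(u)),\qquad\mbox{so that}\quad|\E-\E_0|\le2C_1\Lambda .
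\]

\subsection{The case $N\neq0$}
We use the following classical fact (see \cite{Nu,IV}). Let $\mathbb Z_p$, with $p$ prime, act linearly on $\R^n$, and let $\mathcal O\subset\R^n$ be bounded, open and invariant. If $\Phi:\overline{\mathcal O}\to\R^n$ is continuous, equivariant and nonzero on $\partial\mathcal O$, then $\deg(\Phi,\mathcal O,0)$ is congruent modulo $p$ to the degree of the restriction of $\Phi$ to the fixed subspace.

\begin{proposition}\label{link}
There is $\beta_*$ with the following property. If $\min\beta_a\ge\beta_*$, then there are $m\ge0$ and a continuous map $\varphi_0:S^m\to X$ such that
\begin{equation}\label{gap}
\inf_\varphi\max\,\E\circ\varphi>\max\,\E\circ\varphi_0 ,
\end{equation}
where $\varphi$ runs over the continuous extensions of $\varphi_0$ to the ball.
\end{proposition}
\begin{proof}
Suppose not. Then every map of a sphere into $X$ extends to the ball in such a way that the maximum of $\E_0$ increases by at most $(4C_1+1)\Lambda$.

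Fix a prime $p>M$, and let $\mathbb Z_p$ act on $X$ by rotations. Let $W=\R^k\oplus(\mathbb C^k)^M\oplus\mathbb C$. The action on the first two summands is the one which makes $\Psi$ equivariant, and the action on the last is the standard one. It is free outside $\R^k$. Let $n=\dim W$, and identify $\R^k$ with $F$ by the basis $\{e_j\}$. Let $\mathbb B\subset W$ be the closed ball of radius $\sqrt{A_1\Lambda}$. Choose an equivariant triangulation of $\mathbb B$ in which $\partial\mathbb B$ and $\mathbb B\cap F$ are subcomplexes.

We extend $\zeta\mapsto v^\zeta$ from $\mathbb B\cap F$ to an equivariant map $\varphi:\mathbb B\to X$. We do this first on $\partial\mathbb B$ and then in the interior, by induction on the dimension of the cells. New vertices are sent to a point $v^\zeta$ with $\zeta\in\partial\mathbb B\cap F$. In each free orbit of cells we fill one cell as above, and we define $\varphi$ on the others by rotation. Since $\E_0$ is invariant, Proposition \ref{family} gives
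\[
\max_{\partial\mathbb B}\E_0\circ\varphi\le(C_4-cA_1)\Lambda,\qquad\max_{\mathbb B}\E_0\circ\varphi\le C_4\Lambda ,
\]
where $C_4=C+n(4C_1+1)$ does not depend on $A_1$, $A$ or $\beta$. We choose $A_1$ with $C_4-cA_1<-C_3$, then $A>4\max(C_3,C_4)$, and finally $\beta_*$ so large that Propositions \ref{barrier} and \ref{family} apply.

Let $\mathcal O$ be the set of interior points of $\mathbb B$ at which $\mathcal N\circ\varphi<1$. By Proposition \ref{barrier}, the equivariant map $\Phi=(\Psi\circ\varphi,0):\overline{\mathcal O}\to W$ has no zero on $\partial\mathcal O$. Its image lies in a proper subspace, so its degree is $0$. By Proposition \ref{family}, $\mathcal O\cap F$ is the whole open ball of $F$, and $\Phi(\zeta)=\zeta+O(1)$ on it. So the restriction has degree $1$. This contradicts the congruence above.
\end{proof}

From now on $\beta$ is fixed, with $\min\beta_a\ge\beta_*$ and $\beta\notin\Sigma$, and constants may depend on $\beta$. For $\tau>0$, let $\E^\tau(v)=\E(v)+\frac\tau2\|\nabla v\|_2^2$. A critical point of $\E^\tau$ solves \eqref{pert} with
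\begin{equation}\label{EL}
\chi=\frac{1-(1-t)\mathbf 1_{B_{R_0}}}{1+\tau},\qquad f=\frac{g_0+tg_1}{1+\tau}-g_0-g_1,\qquad t=\Theta'(\mathcal G(u)).
\end{equation}
For small $\tau$, these coefficients satisfy the assumptions of Section 2.

\begin{proposition}\label{crit}
For almost every small $\tau>0$, the functional $\E^\tau$ has a critical point, and the associated $u$ is of type $(S,\beta)$.
\end{proposition}
\begin{proof}
Let $\Gamma(\tau)=\inf_\varphi\max\E^\tau\circ\varphi$, over the extensions of $\varphi_0$. This function is nondecreasing, and by \eqref{gap} it exceeds $\max\E^\tau\circ\varphi_0$ for small $\tau$. Suppose that $\Gamma'(\tau)$ exists. Take $\tau_n\downarrow\tau$ and extensions $\varphi_n$ with $\max\E^{\tau_n}\circ\varphi_n\le\Gamma(\tau_n)+\tau_n-\tau$. For large $n$, every point $v$ in the image of $\varphi_n$ with $\E^\tau(v)\ge\Gamma(\tau)-(\tau_n-\tau)$ satisfies $\frac12\|\nabla v\|_2^2\le\Gamma'(\tau)+3$. The quantitative deformation lemma \cite[Lemma 2.3]{Wi} therefore gives a sequence $v^n$ with
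\[
\E^\tau(v^n)\to\Gamma(\tau),\qquad(\E^\tau)'(v^n)\to0,\qquad\|\nabla v^n\|_2\le C .
\]

We show that $v^n$ is bounded in $X$. Test $(\E^\tau)'(v^n)$ with $\psi\rho$, where $\psi\ge0$ is a nonzero radial cut-off function supported outside $B_{R_0}$. This gives $\int\psi(|H|^2-s)\le C$. By the inequalities of Jensen and Poincar\'e, $[v^n_a]\le C$ for all $a$. For $a\in J$, \eqref{MT} now gives $\int h_a(1+s)\le Ce^{[v_a^n]}$. Testing with the constant $\omega_a$ shows that this integral is bounded below by a positive number. Hence $[v^n_a]$ and $\int h_a$ are bounded for $a\in J$. The bound on the energy then yields
\[
\int\min(|P_Sv^n|^2,1)\le C+C\int_{|x|>R_0}|H-P_S\rho|^2\le C+C\|P_Sv^n\|_2 .
\]
For $\psi\in H^1(\R^2)$, the Sobolev inequality applied to $(|\psi|-\frac12)_+$ gives $\|\psi\|_2^2\le C(1+\|\nabla\psi\|_2^2)\int\min(|\psi|^2,1)$. It follows that $\|P_Sv^n\|_2$ is bounded, and so is $\|v^n\|_X$.

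Let $v$ be a weak limit. By local compactness, $\mathcal G(u^n)\to\mathcal G(u)$, and $(\E^\tau)'(v)$ vanishes on compactly supported functions. These are dense in $X$, so $v$ is a critical point. We have $\Delta P_Sv\in L^2$, whence $P_Sv\to0$ at infinity. Testing with constants gives $\int\Delta\bar v=0$. Since $\beta_a>1$, \eqref{MT} gives $\int|\Delta\bar v|^2(1+|x|)^{2+\e'}<\infty$ for some $\e'>0$. Thus the logarithmic potential of $\Delta\bar v$ is bounded, and it differs from $\bar v$ by a constant. Therefore $u$ is of type $(S,\beta)$.
\end{proof}

Choose $\tau_n\to0$ and critical points $v^n$ of $\E^{\tau_n}$. In \eqref{EL} we have $\chi_n\to1$ outside $B_{R_0}$ and $\int f_n\to0$. By Proposition \ref{compact} and elliptic estimates, a subsequence of $v^n$ converges in $C^1_{loc}$. The limit gives a solution $u$ of type $(S,\beta)$ of \eqref{pert}, with the coefficients \eqref{EL} for $\tau=0$. By Lemma \ref{basic}, $|\mathcal G(u)|\le C_1\Lambda$, so $t=1$. Hence $\chi=1$ and $f=0$, and $u$ solves \eqref{cs}.

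\subsection{The radial case}
If $N=0$, or if all vortex points are at the origin, then $\E^\tau$ is invariant under rotations. We repeat the argument in the subspace of radial functions in $X$, which contains the family $v^\zeta$. Critical points on this subspace are critical points on $X$, and Proposition \ref{compact} applies to them also when $N=0$. This completes the proof of Theorem \ref{main}. \hfill$\square$

\medskip
\noindent{\bf Remark.}
Some lower bound on $\beta$ is necessary, as the Pohozaev identity shows for radial solutions \cite{HL}, but our $\beta_*$ is not claimed to be optimal. We do not know whether $\Sigma$ can be omitted. The argument also does not show that the solution obtained is close to $U$.

\end{document}
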